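\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\I}{\mathcal I}
\newcommand{\M}{\mathcal M}
\newcommand{\Ha}{\mathcal H}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Div}{div}

\title[The second term in polytopal approximation]{Derivation of the second
term in the best approximation of convex bodies by circumscribed polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

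\begin{document}

\begin{abstract}
Let $K\subset\R^3$ be a smooth convex body of positive curvature. We prove that
the least volume of a polytope with $n$ facets containing $K$ is
$|K|+c_1n^{-1}+c_2n^{-3/2}+o(n^{-3/2})$, with $c_2>0$. The coefficient $c_1$ is
classical. We identify $c_2$ through the least grain boundary energy of a
polycrystal covering $\partial K$, with a surface tension that does not depend
on $K$. Expansions of the same form follow for the isoperimetric problem for
polyhedra and for optimal quantization on the sphere.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the polytopes with $n$ facets that best approximate a smooth
convex body of $\R^3$ from outside. It has two aims. One is to prove that the
error has a two-term asymptotic expansion. The other is to derive the
variational problem that determines the second coefficient.

The leading term, of order $1/n$, goes back to Fejes T\'oth \cite{FT} and Gruber
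\cite{G91}. It reflects the fact that most facets of an optimal polytope are
almost regular hexagons in a suitable metric \cite{G99}. For plane convex
bodies, Ludwig \cite{Lu} found the second term and Tabachnikov \cite{Ta}
obtained a full asymptotic series. Gruber asked whether the leading term extends
to an expansion in higher dimensions; see \cite{G02,G07}. In $\R^3$ the
remainder has been estimated in \cite{Bo,G02}. To our knowledge the best
published bound is $O(n^{-5/4})$, and the existence of a second coefficient has
been open even for the ball.

The difficulty is that a hexagonal pattern cannot follow a curved surface
without strain. Physical theory and experiment indicate that large curved
crystals relieve this strain by chains of dislocations, called scars
\cite{BNT,Ba}. We shall see that the second term is exactly the energy of such
grain boundaries.

More precisely, let $M=\partial K$ be $C^\infty$, with outer normal
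$\mathbf n$, second fundamental form $\mathrm{II}$ and Gauss curvature
$\kappa>0$. A finite set $X\subset M$ defines a polyhedron $P(X)\supset K$,
bounded by the tangent planes at its points. Let $t(x,p)\in[0,\infty]$ be the
distance from $x\in M$ to the tangent plane at $p$, along the ray of direction
$\mathbf n(x)$. We consider
\[
E(X):=\int_M\min_{p\in X}f(x,t(x,p))\,d\Ha^2(x),\qquad
E_n:=\min_{\#X\le n}E(X),
\]
where
\begin{itemize}
\item[(i)] $f\in C^\infty(M\times[0,\infty))$ and $f(x,0)=0$;
\item[(ii)] $\partial_tf>0$, and $f(x,\infty)$ is understood as a limit.
\end{itemize}
The minimum exists by Fatou's lemma. If $f=t+Ht^2+\kappa t^3/3$, with $H$ the
mean curvature, then $E(X)=|P(X)\setminus K|$. Set
\[
g:=\big(\tfrac12\partial_tf(\cdot,0)\big)^{1/2}\kappa^{-1/4}\,\mathrm{II},
\qquad A:=\mathrm{area}_g(M),\qquad G:=\frac5{18\sqrt3}.
\]
By uniformization we identify $M$ with $\C\cup\{\infty\}$, so that
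$g=\lambda^2|dz|^2$. We put $B:=(\partial_2\log\lambda,-\partial_1\log\lambda)$.

A hexagonal pattern turned by the angle $\theta$ has \emph{orientation}
$q=e^{6i\theta}$. The limiting orientation fields are those that are parallel
for $g$ apart from jumps:
\[
\mathcal Q:=\{q\in SBV_{loc}(\C;\Sp^1):\ \nabla q=6iqB\ \text{a.e.}\},\qquad
\I(q):=\int_{J_q}\varphi(q^+,q^-,\nu_q)\,\lambda\,d\Ha^1 .
\]
Here $\varphi$ is given by the planar cell formula \eqref{phi}, which involves
neither $K$ nor $f$. Our main result, Theorem \ref{main}, is that
\[
E_n=G\frac{A^2}{n}+\gamma\Big(\frac An\Big)^{3/2}+o(n^{-3/2}),\qquad
\gamma=\min_{\mathcal Q}\I\in(0,\infty).
\]
It rests on the lower bound of Theorem \ref{lower} and the upper bound of
Theorem \ref{upper}. We do not compute $\varphi$ explicitly, and we make no
claim about further terms.

The method comes from the work of M\"uller and Palombaro \cite{MP} on rods with
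a lattice mismatch. They cut a square into four and join translated copies of a
nearly optimal profile by interpolating in thin sectors. This lowers the elastic
energy at the price of dislocations. Here the subdivision is iterated, and the
interpolation is done modulo the lattice. We use the construction to transplant
configurations between the plane and the curved surface, in both directions,
with an asymptotically negligible change of energy. As in \cite{MP}, geometric
rigidity \cite{FJM} controls the cut-offs.

For a continuum model in the flat plane, the Read--Shockley law \cite{RS} was
proved by Lauteri and Luckhaus \cite{LL}, and the limiting grain boundary energy
was derived by Fortuna, Garroni and Spadaro \cite{FGS}; see also \cite{CS}.
These are the closest results to our limit problem, but they do not apply here.
The coordination of our points is arbitrary, and the curvature is not negligible
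on any region of fixed size. The substitute we need is Proposition \ref{key}.

\section{Preliminary results}

The letters $C,c$ stand for positive constants, independent of the small length
$\e$, and $o(1)$ refers to $\e\to0$. Always $L:=\e^{-1/3}$, and $k$ runs over the
powers of two $1,2,4,\dots$. We write $Q_r$ for the square of side $r$ centered
at $0$, $z_S$ for the center of a square $S$, and $tS$ for its concentric
dilate. For $BV$ functions we refer to \cite{AFP}.

Let $\omega(t):=t\log(2e/t)$ for $t\le2$ and $\omega(t):=2$ for $t\ge2$. This
function is nondecreasing, concave and subadditive. Splitting the sum at
$k\approx|a-b|^{-1}$ gives
\begin{equation}\label{omega}
c\,\omega(|a-b|)\le\sum_k\frac{|a^k-b^k|}{k}\le C\omega(|a-b|)
\qquad(a,b\in\Sp^1).
\end{equation}

\begin{theorem}[\cite{FJM}]\label{fjm}
Let $U\subset\R^2$ be a bounded Lipschitz domain. For every
$u\in W^{1,2}(U;\R^2)$ there is $R\in SO(2)$ with
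$\|Du-R\|_{L^2(U)}\le C(U)\|\dist(Du,SO(2))\|_{L^2(U)}$. The constant is
invariant under similarities of $U$.
\end{theorem}

We also need a Poincar\'e inequality. If $v$ is bounded and
$Dv=\Div\mathsf F+\mathsf f$ in a disc $\Delta$ of radius $t$, then
\begin{equation}\label{poinc}
\inf_{b\in\C}\int_\Delta|v-b|\le
Ct\big(\|\mathsf F\|_{L^2(\Delta)}+\|\mathsf f\|_{L^1(\Delta)}\big).
\end{equation}
This follows by scaling and duality. Indeed, by Bogovski\u\i's theorem
\cite[III.3]{Ga}, a bounded function with mean zero on the unit disc is the
divergence of a field with controlled norm in $W^{1,4}_0\subset L^\infty$.

\subsection*{The energy of a cell}
For a convex polygon $F$ with $0$ in its interior, let
\[
\Psi(F):=\int_F|y|^2dy-2G|F|+G .
\]
If $F$ is a hexagon, let $\dev F$ be the distance of its vertices from those of
the nearest regular hexagon of area one centered at $0$, truncated at $1$.
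Otherwise let $\dev F:=1$. The next lemma is a stable form of Fejes T\'oth's
moment inequality. Its use together with Euler's relation is classical
\cite{FT,G99,BPT}.

\begin{lemma}\label{polygon}
If $F$ has $j$ sides, then $\Psi(F)+\frac3{100}G^2(j-6)\ge c(\dev F)^2$.
\end{lemma}

\begin{proof}
Cut $F$ into triangles with apex $0$, apex angles $\alpha_i$, areas $a_i$ and
radial sides $r_i,r_{i+1}$. Put $h(\alpha):=3\sin\alpha/(2+\cos\alpha)$,
$h_i:=h(\alpha_i)$ and $m_j:=jh(2\pi/j)$, so that $m_6=1/G$. The $i$th triangle
has second moment $\frac{a_i}6(r_i-r_{i+1})^2+a_i^2/h_i$. Hence
\[
\Psi(F)=\sum_i\frac{a_i}6(r_i-r_{i+1})^2+\sum_i\frac{(a_i-Gh_i)^2}{h_i}
+G^2\Big(m_6-\sum_ih_i\Big).
\]
Since $h''=6\sin\alpha(\cos\alpha-1)/(2+\cos\alpha)^3<0$ on $(0,\pi)$, we have
$\sum h_i\le m_j$. Moreover
\[
m_3<m_4=6,\quad m_5<6.179,\quad m_6>6.235,\quad m_7<6.259,\quad m_j<2\pi .
\]
So $m_j\le m_6+\frac3{100}(j-6)-\frac1{200}$ for $j\ne6$, which settles that
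case. For $j=6$ the three terms are nonnegative, and we may assume that $\Psi$
is small. The third gives $\alpha_i=\pi/3+O(\sqrt\Psi)$, the second then gives
$a_i=1/6+O(\sqrt\Psi)$, and the first gives $r_i-r_{i+1}=O(\sqrt\Psi)$.
\end{proof}

\subsection*{Planar configurations}
We work in bounded parts of $\C$ with a smooth weight $\lambda>0$. The
\emph{flat} case is $\lambda=1$. A set $X$ is \emph{Delone} in $U$, with constant
$\rho$, if in the metric $\lambda|dz|$ its points are at least $\e/\rho$ apart
and every point of $U$ is within $\rho\e$ of $X$. Constants may depend on $\rho$
and on the local bounds for $\lambda$.

Let $\Lambda:=s_0(\Z+e^{i\pi/3}\Z)$, with $s_0^2=2/\sqrt3$. Its Voronoi cells
have area one and circumradius less than $0.63$. For $p\in X$ put
$X_p:=\lambda(p)(X-p)/\e$. Let $F_p$ be the Euclidean Voronoi cell of $0$ in
$X_p$, and $\Psi_p:=\Psi(F_p)$.

The \emph{distortion} $\eta_p$ is the least $\eta\le1$ such that, for some
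$a\in\Sp^1$, the set $X_p\setminus\{0\}$ consists of six points within $\eta$ of
the respective points $as_0e^{ij\pi/3}$, and of points of modulus at least
$3/2-\eta$. We put $q_p:=a^6$ for one such $a$. If there is no such $\eta$, we
put $\eta_p=q_p=1$. Let $q_X(z):=q_p$ for a point $p\in X$ nearest to $z$. Let
$\eta_X(z):=\max\{\eta_p:|p-z|\le C_0\e\}$, where $C_0\e$ is a large multiple of
the covering radius. Finally,
\[
\E(X,U):=\e\sum_{p\in X\cap U}\Psi_p,\qquad
\D(X,U):=\e\sum_{p\in X\cap U}\eta_p^2 .
\]

\begin{lemma}\label{pert}
For Delone sets, $\dev F_p\le C\eta_p$ and $|\Psi_p|\le C\eta_p^2$. Suppose that,
in a sufficiently large fixed disc, $X'_{p'}$ arises from $aX_p$, $|a|=1$, by
moving each point by at most $t$. Then
\[
|\eta_{p'}-\eta_p|\le t,\qquad |q_{p'}-a^6q_p|\le C(\eta_p+t),\qquad
|\Psi_{p'}-\Psi_p|\le Ct(\eta_p+t).
\]
The last bound holds for any perturbation of size $t$ of the half-planes that
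define $F_p$.
\end{lemma}

\begin{proof}
The bounds for $\eta$ and $q$ follow from the definition. If $\eta_p+t$ is small,
only the six nearest points contribute sides, because $0.63<3/4$. Then $\Psi$ is
a smooth function of the six lines. By Lemma \ref{polygon} it vanishes, together
with its gradient, at the regular hexagon. If $\eta_p+t$ is not small, it is
enough to note that the cells are bounded and differ by a set of area $O(t)$.
\end{proof}

\begin{lemma}\label{euler}
Let $\zeta\ge0$ be Lipschitz with compact support, and let $X$ be Delone near
the support. If $\zeta'_p$ is the Lipschitz constant of $\zeta$ within distance
$C\e$ of $p$, then
\[
\sum_p\zeta(p)\Psi_p\ge c\sum_p\zeta(p)\eta_p^2-C\e\sum_p\zeta'_p\eta_p .
\]
\end{lemma}

\begin{proof}
Let the Voronoi cell of $p$ have $j_p$ sides and angle $\alpha_{pv}$ at the
vertex $v$. Put $\beta_{pv}:=\frac3\pi\alpha_{pv}-2$. Then
$|\beta_{pv}|\le C\eta_p$, $\sum_v\beta_{pv}=j_p-6$ and
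$\sum_p\beta_{pv}=6-2\deg v\le0$. Thus
\[
\sum_p\zeta(p)(j_p-6)\le\sum_{p,v}(\zeta(p)-\zeta(v))\beta_{pv}
\le C\e\sum_p\zeta_p'\eta_p .
\]
By Lemma \ref{polygon}, it remains to see that
$\eta_p\le C\max_{|p'-p|\le C\e}\dev F_{p'}$. We may assume that this maximum is
small. The six neighbors of $p$ are its reflections in the sides of its cell.
The cell and the next two rings of cells are close to nineteen cells of the
honeycomb. So $X_p$ has no further point of modulus at most $3/2$.
\end{proof}

Fix a small $\eta_0$, and call $p$ a \emph{defect} if $\eta_p\ge\eta_0$. Any other
point is surrounded by six almost equilateral Delaunay triangles. By monodromy,
each simply connected open subset of $\{\eta_X<\eta_0\}$ carries a
\emph{developing map} $u$. This map is continuous and preserves orientation, and
on each Delaunay triangle it is the restriction of an affine map onto a triangle
of $\e\Lambda$. It is unique up to the maps $y\mapsto e^{ij\pi/3}y+b$ with
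$b\in\e\Lambda$, and $X=u^{-1}(\e\Lambda)$ on its domain.

On a triangle with vertex $p$ we have $|Du-\lambda(p)\bar a|\le C\eta_p$ with
$a^6=q_p$, where complex numbers act by multiplication. Suppose that $u$ is
defined on a domain $W$ of fixed shape and diameter $s\ge\e$, and let
$\lambda_W$ be a value of $\lambda$ on $W$. Theorem \ref{fjm} gives $a\in\Sp^1$
with
\begin{equation}\label{rig}
\int_W|Du-\lambda_W\bar a|^2+|q_X-a^6|^2\le C\int_W(\eta_X^2+s^2).
\end{equation}

\subsection*{Reduction to planar cells}
On $M$ we use bounded parts of the charts $z$ and $1/z$. By Lemma \ref{pert}, a
change of chart alters $\eta_p$ by $O(\e)$ and $\Psi_p$ by $O(\e\eta_p+\e^2)$.

\begin{proposition}\label{reduce}
Let $\e=(A/n)^{1/2}$. Minimizers for $E_n$ have $n$ points and are Delone,
uniformly for large $n$. If $X\subset M$ is Delone, the facet of $P(X)$ at $p$
projects to a set $V_p\subset M$ of $g$-area $\e^2(1+O(\eta_p+\e))$, and
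\begin{equation}\label{red}
\frac{E(X)-GA^2/n}{\e^3}=\E(X,M)+G\e(n-\#X)+O\Big(\e+\e^2\sum_p\eta_p\Big).
\end{equation}
\end{proposition}

\begin{proof}
Write $f(x,t(x,p))\,d\Ha^2=w(x,p)\,dA_g$, and let $d$ be the distance of $g$.
Then $w\ge cd^2$. Near the diagonal $w$ is smooth and, by the choice of $g$,
equal to $d^2+O(d^3)$. The projection is the nearest point map $\pi$ onto $K$,
and $V_p$ is the set where $w(\cdot,p)$ is minimal.

For the first claim we follow \cite{G04}. Adding a point lowers $E$, so a
minimizer has $n$ points. Let $r$ be its covering radius. Comparison with a net
gives $cr^4\le E_n\le C\e^2$, so $r\to0$. Adding a farthest point gains at least
$cr^4$, and does not increase the cost of deleting another point. By minimality,
deleting any point therefore costs at least $cr^4$.

By counting, some $p$ has a neighbor within $C\e$ and satisfies
$\mathrm{area}_g(V_p)\le C\e^2$ and $\int_{V_p}w\le C\e^4$. Deleting this point
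costs at most $C\e^4$, so $r\le C\e$. Also $r\ge c\e$, by comparison of areas.
If two points have distance $s\le\e$, deleting one costs at most $C\e^3s$.
Hence $s\ge c\e$.

Now let $X$ be Delone, and identify $(T_pM,g_p)$ isometrically with $\C$ through
the chart. The facet at $p$ is $p+\e\hat F_p$, where $\hat F_p$ is defined by
$(p+\e y-p')\cdot\mathbf n(p')\le0$ for the points $p'\in X$ within $C\e$ of $p$.
By Taylor's formula these conditions read
$y\cdot(\xi+O(\e))\le|\xi|^2/2+O(\e)$, with $\xi\in X_p\setminus\{0\}$. So Lemma
\ref{pert} applies to $\hat F_p$ with $t=C\e$.

In the coordinates $x=\pi(p+\e y)$ we have
\[
\e^{-2}dA_g=(1+\e l_1(y)+O(\e^2))\,dy,\qquad
\e^{-4}w\,dA_g=(|y|^2+\e l_3(y)+O(\e^2))\,dy,
\]
with odd polynomials $l_1,l_3$. Their integrals over $\hat F_p$ are
$O(\eta_p+\e)$, since the regular hexagon is centrally symmetric. This gives the
area of $V_p$, and
\[
\e^{-4}\int_{V_p}w\,dA_g-2G\e^{-2}\mathrm{area}_g(V_p)+G
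=\Psi_p+O(\e\eta_p+\e^2).
\]
Summing over $p$ and using $A=n\e^2$ yields \eqref{red}.
\end{proof}

\section{Formation of dislocations and the cost of a grain boundary}

Take first $\lambda=1$ and $\e=1$. For $b=a^6\in\Sp^1$ put $\Lambda_b:=a\Lambda$.
Given $b^\pm,\nu\in\Sp^1$, define the bicrystal
\[
Y_0:=(\Lambda_{b^+}\cap\{x\cdot\nu\ge1\})\cup(\Lambda_{b^-}\cap\{x\cdot\nu\le-1\}).
\]
Let $Q_T^\nu$ be the square of side $T$ centered at $0$ with a side normal to
$\nu$. We set
\begin{equation}\label{phi}
\begin{gathered}
m(T):=\inf\{\E(Y,Q_T^\nu):\ Y\text{ locally finite},\
Y=Y_0\text{ outside }Q^\nu_{T-20}\},\\
\varphi(b^+,b^-,\nu):=\liminf_{T\to\infty}\frac{m(T)}T .
\end{gathered}
\end{equation}
Clearly $m(T)\le CT$, and $\varphi(a^6b^+,a^6b^-,a\nu)=\varphi(b^+,b^-,\nu)$ for
$|a|=1$.

Competitors may be taken Delone with an absolute constant. Indeed, the union $V$
of the cells of $Y\cap Q_T^\nu$ does not depend on $Y$, and
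\[
\E(Y,Q_T^\nu)=\int_V\dist^2(x,Y)\,dx+G\,\#(Y\cap Q^\nu_T)-2G|V|.
\]
Adding the center of a large empty disc lowers this by a definite amount. When
there is no such disc, so does deleting one of two very close points. The
process stops after finitely many steps.

For such competitors apply Lemma \ref{euler}, with $\zeta=1$ on $Q^\nu_{T+C}$ and
$\zeta=0$ outside $Q^\nu_{T+C+1}$. It gives
\begin{equation}\label{coerc}
\E(Y,Q^\nu_T)\ge c\,\D(Y,Q^\nu_T)-C .
\end{equation}
In particular $\varphi\ge0$. Filling the square with $\Lambda_b$ shows that
$\varphi(b,b,\nu)=0$.

We return to general $\lambda$ and small $\e$. The next lemma says that the main
cost of joining two crystals comes from their difference in orientation.

\begin{lemma}\label{glue}
Consider a grid of half-open squares of side $\ell\in[\sqrt\e,1]$. For each
square $S$ let $X_S$ be Delone in $2S$ with constant $\rho$. Let $\Sigma$ be the
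set of edges $\sigma$ between squares $S,S'$ with $X_S\ne X_{S'}$. Let $N_\sigma$
be the $10L\e$-neighborhood of $\sigma$, and
\[
\mathcal C(\sigma):=\int_\sigma\omega(|q_{X_S}-q_{X_{S'}}|)\,d\Ha^1
+\ell\,\frac{\log L}L
+L\log^2\!L\,\big(\D(X_S,N_\sigma)+\D(X_{S'},N_\sigma)\big).
\]
For small $\e$ there is a set $X$, Delone with a constant depending only on
$\rho$, which agrees with $X_S$ in $S$ at distance more than $2L\e$ from the
edges in $\Sigma$. For every finite union $\Omega$ of squares,
\begin{equation}\label{glueest}
\Big|\E(X,\Omega)-\sum_{S\subset\Omega}\E(X_S,S)\Big|
\le C\sum_{\sigma\in\Sigma,\ \sigma\cap\overline\Omega\ne\emptyset}\mathcal C(\sigma),
\end{equation}
and the same holds with $\D$ in place of $\E$.
\end{lemma}

\begin{proof}
Divide each $\sigma\in\Sigma$ into intervals $I$ of length between $L\e$ and
$2L\e$. Let $e_I$ be the sum of $\eta_p^2$ over the points of $X_S$ and $X_{S'}$
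in the square of side $5L\e$ concentric with $I$. Near $I$ we measure lengths in
units of $\e/\lambda_I$, where $\lambda_I$ is a value of $\lambda$ on $I$. We
shall mark certain points and intervals as \emph{cores}. If $e_I>\log^{-2}L$, the
whole of $I$ is a core.

\emph{Interpolation.} Otherwise neither set has defects near $I$. Let $u,u'$ be
their developing maps, divided by $\e$. Since $L^4\e^2=L^{-2}$, estimate
\eqref{rig} gives $a,a'\in\Sp^1$ with
\begin{equation}\label{clean}
\int|Du-\bar a|^2+|Du'-\bar a'|^2+|q_{X_S}-a^6|^2+|q_{X_{S'}}-a'^6|^2
\le C(e_I+L^{-2}).
\end{equation}
The integral is over the concentric square of original side $4L\e$. Multiplying
$u'$ by a sixth root of unity, we arrange that $t:=|a-a'|\le|a^6-a'^6|$.

The gradients are constant on triangles of unit size. So on a slightly smaller
square $|Du-\bar a|+|Du'-\bar a'|\le C/\log L$. By Poincar\'e's inequality, the
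averages of $u-\bar az$ over nested squares of sides $1,2,4,\dots$ change by at
most $C/\log L$ at each step. Hence $u-\bar az$ has bounded oscillation, and so
has $u'-\bar a'z$.

Divide $I$ into $1+\lfloor tL\rfloor$ equal intervals $J$, and mark their
endpoints as cores. If necessary subdivide further by a bounded factor, so that
$t|J|\le1$. Let $R_J$ be the open square with diagonal $J$. These squares are
pairwise disjoint, also for different edges. On $R_J$ the map $u'-u$ has bounded
oscillation, so $|u'-u-b|\le C$ for some $b\in\Lambda$.

Consider the rhombus with long diagonal $J$ and short diagonal of length $|J|/2$.
Let $\chi$ pass linearly from $0$ to $1$ across it, along each normal to $J$. In
the rest of $R_J$ let $\chi=0$ on the side of $S$ and $\chi=1$ on the side of
$S'$. The map $v:=u+\chi(u'-u-b)$ satisfies
\begin{equation}\label{Dv}
|Dv-\bar a|\le|Du-\bar a|+|Du'-\bar a'|+\frac C{\dist(\cdot,\partial J)}
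\quad\text{in }R_J .
\end{equation}
Take the points $v^{-1}(\Lambda)$ in each $R_J$, and $X_S$ in the rest of each
$S$. The two prescriptions agree in $R_J$ outside the rhombus. Delete all points
within a large fixed distance $C_1$ of the cores. Refill that region with a
maximal family of points at distance at least $1$ from each other and from the
retained points. This defines $X$.

\emph{Estimate.} At distance more than $C_1/2$ from the cores, the right side of
\eqref{Dv} is small. There $v$ is locally a small Lipschitz perturbation of a
rotation. Thus $X$ is Delone. For small $\e$, the radius $C_1$ and the Delone
constant depend only on $\rho$.

Consider a point $p$ at distance more than $2C_1$ from the cores whose
neighborhood has changed. It is close to a rhombus, and $\eta_p$ is at most
$CL\e$ plus $C$ times the supremum of \eqref{Dv} near $p$. For points nearer to
the cores we use $\eta_p\le1$. The changed points near $I$ therefore contribute
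to $\sum\eta_p^2$ at most
\[
C+C\sum_{J\subset I}\log(2+|J|)\le C(\log L+L\omega(t)).
\]
The orientations are constant on cells of unit size. So \eqref{clean} also
bounds $\int_I|q_{X_S}-a^6|^2$ and $\int_I|q_{X_{S'}}-a'^6|^2$. Since
$\omega(x)\le C(Lx^2+L^{-1})\log L$, subadditivity gives
\[
L\omega(t)\le C\int_I\omega(|q_{X_S}-q_{X_{S'}}|)+C(1+Le_I)\log L .
\]
If $I$ is itself a core, its contribution is at most
$CL\le CL\,e_I\log^2L$.

Now sum over $I$ and return to the original units. The old contributions of the
changed points are bounded by the last term of $\mathcal C(\sigma)$, apart from
boundedly many points at each corner, which the second term absorbs. Since
$|\Psi_p|\le C\eta_p^2$, both estimates follow.
\end{proof}

\begin{proposition}\label{profile}
The function $\varphi$ is continuous. Given $b^\pm,\nu$ and $\delta>0$, there are
$T>0$ and a set $Y\subset\C$, Delone at scale $1$ with an absolute constant, such
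that $Y=\Lambda_{b^\pm}$ in $\{\pm x\cdot\nu>T\}$ and
\[
\E\big(Y,\{(j-\tfrac12)T\le x\cdot\nu^\perp<(j+\tfrac12)T\}\big)
\le(\varphi(b^+,b^-,\nu)+\delta)\,T\qquad(j\in\Z).
\]
\end{proposition}

\begin{proof}
We use Lemma \ref{glue} in the flat case with $\e=1/T$ and $\ell=1$. Choose
$T\to\infty$ and Delone competitors $Y_T$ for $m(T-30L)$ with energy
$\varphi T+o(T)$. Put translates of $\e Y_T$ in the row of unit squares centered
on $\{x\cdot\nu=0\}$, and put $\e\Lambda_{b^\pm}$ above and below it. Each edge
has
\[
\mathcal C(\sigma)\le C\big(\e+L^{-1}\log L+\e L^2\log^2L\big)=o(1).
\]
Applying \eqref{glueest} to columns of three squares and rescaling gives $Y$.

Next put $\e Y_T$ in the central square only, and the rescaled bicrystal for
$\tilde b^\pm$ in all other squares. The result is a competitor on
$Q^\nu_{T+30L}$ after rescaling. Hence
$\varphi(\tilde b^+,\tilde b^-,\nu)\le\varphi(b^+,b^-,\nu)
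+C\sum_\pm\omega(|\tilde b^\pm-b^\pm|)$.
Together with rotation invariance, this proves continuity.
\end{proof}

From now on $\e^{3/10}\le\ell\le2\e^{3/10}$. Then each of
\begin{equation}\label{scales}
\frac1{L\ell},\qquad\frac{L^2\e}\ell,\qquad\frac{\ell^2}{\sqrt\e},\qquad
\frac{\sqrt\e}\ell
\end{equation}
is $O(\e^{1/30})$. The functions $\tau_S:=\ell^{-2}\,1_S*1_{Q_\ell}$ form a
partition of unity. Each $\tau_S$ vanishes outside $2S$ and has Lipschitz
constant at most $C/\ell$.

\begin{proposition}\label{patch}
Let $\Omega$ be a square of bounded size made of grid squares. For the squares
$S$ within $2\ell$ of $\Omega$, let $X_S$ be Delone in $4S$. Suppose that
$\D_0:=\sum_S\D(X_S,3S)$ is bounded, and put
\[
\M:=\frac1\ell\sum_{S,S'\ \mathrm{adjacent}}\int_{2S\cap2S'}
\omega(|q_{X_S}-q_{X_{S'}}|).
\]
For some $x\in Q_\ell$, the set $X$ obtained by gluing the $X_S$ on the shifted
squares $S+x$ satisfies
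\begin{align*}
\E(X,\Omega+x)&\le\e\sum_{S\subset\Omega}\sum_{p\in X_S}\tau_S(p)\Psi_p+C\M+o(1),\\
\D(X,\Omega+x)&\le C(\D_0+\M)+o(1).
\end{align*}
\end{proposition}

\begin{proof}
Average over $x\in Q_\ell$. The mean of $\sum_S\E(X_S,S+x)$ is the double sum
above. A given point lies in $N_{\sigma+x}$ for a fraction at most $CL\e/\ell$ of
the shifts. By \eqref{scales}, the mean of $\sum_\sigma\mathcal C(\sigma+x)$ is
therefore at most $C\M+o(1)$. Choose $x$ for which the upper bound for
$\E(X,\Omega+x)$ in \eqref{glueest} does not exceed its mean. Since
$|\sum_S\E(X_S,S+x)|\le C\D_0$, for this $x$ we also have
$\sum_\sigma\mathcal C(\sigma+x)\le C(\D_0+\M)+o(1)$.
\end{proof}

We now pass between the weight $\lambda$ and the flat plane. Given a grid square
$S$ and a real affine function $\theta_S$ with gradient $B(z_S)$, let
\[
u_S(z):=z_S+\lambda(z_S)e^{-i\theta_S(z_S)}
\big[(z-z_S)+\partial_z\log\lambda(z_S)\,(z-z_S)^2\big].
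\]
This map is injective on $9S$, where $u_S'=\lambda e^{-i\theta_S}+O(\ell^2)$. Let
$Y=u_S(X)$, with $X$ measured with the weight $\lambda$ and $Y$ with the flat
weight. Then Lemma \ref{pert} applies with $t=C\ell^2$. In particular
\begin{equation}\label{transfer}
q_Y(u_S(z))=e^{-6i\theta_S(z)}q_X(z)+O(\eta_X(z)+\ell^2).
\end{equation}
If $\D$ is bounded, then $\sum\eta_p\le C\e^{-3/2}$. The total change in the
numbers $\e\Psi_p$, over all squares, is then at most
\begin{equation}\label{transfer2}
C\e\sum_p\ell^2(\eta_p+\ell^2)=o(1).
\end{equation}
The angles $\theta_S$ will be chosen by repeated subdivision into four.

\begin{lemma}\label{tree}
Let a square of bounded side $r=2^m\ell$ be divided into squares $S$ of side
$\ell$. The functions $\theta_S$ can be chosen so that $|\theta_S|\le Cr$ on $9S$
and
\[
\sum_{S,S'\ \mathrm{adjacent}}\ell\,
\omega\Big(\sup_{3S}|\theta_S-\theta_{S'}|\Big)\le Cr^2 .
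\]
\end{lemma}

\begin{proof}
On the whole square $Q$ take $\theta_Q:=B(z_Q)\cdot(z-z_Q)$. For each quarter
$Q''$ of a dyadic square $Q'$, put
$\theta_{Q''}:=\theta_{Q'}(z_{Q''})+B(z_{Q''})\cdot(z-z_{Q''})$. If $Q'$ has side
$2^{-j}r$, then $|\theta_{Q''}-\theta_{Q'}|\le C4^{-j}r^2$ on $9Q''$. The same
bound therefore holds for $\theta_S-\theta_{S'}$ on $3S$, if the last common
ancestor of $S$ and $S'$ has side $2^{-j}r$. The edges between such pairs have
total length $2^{j+1}r$. Finally,
\[
\sum_j2^jr\,\omega(4^{-j}r^2)\le Cr\,\omega(r^2)\sum_j(1+j)2^{-j}\le Cr^2.
\qedhere
\]
\end{proof}

Call a family of sets $X$, indexed by $\e$, \emph{tame} in $\Omega$ if it is
Delone near $\Omega$ with an absolute constant, $\D(X,\Omega)$ is bounded, and
$\sum_{p\in X\cap\Omega}\eta_p=o(\e^{-3/2})$.

\begin{proposition}\label{crystal}
Every square $Q$ of bounded side $r$ carries a tame family with
$\D(X,Q)\le Cr^2+o(1)$.
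\end{proposition}

\begin{proof}
Apply Lemma \ref{tree} to $2Q$, and Proposition \ref{patch} to the sets
$X_S:=u_S^{-1}(\e\Lambda)$. Here $\D_0\le C\ell^4/\e=o(1)$, and
$\M\le Cr^2+C\omega(\ell^2)/\ell$. All points have $\eta_p\le C\ell^2=o(\sqrt\e)$,
except for the $o(\e^{-2})$ points near the edges. For these we use the
Cauchy--Schwarz inequality and the bound on $\D$.
\end{proof}

\section{Compactness and lower bound}

\begin{theorem}\label{lower}
Let $\e\to0$, and let $X=X_\e\subset\C$ be Delone with $\D(X,\cdot)$ bounded,
uniformly on each bounded set. Along a subsequence, $q_X\to q\in\mathcal Q$ in
$L^1_{loc}$, and $\E(X,\cdot)$ converges weakly$^*$ to a measure $\mu\ge0$. For
bounded open sets $U\Subset U'$,
\begin{equation}\label{RS}
\sum_k\frac1k|Dq^k-6ikq^kB|(U)\le C\limsup_{\e\to0}\D(X,U'),
\end{equation}
where $C$ does not depend on $\dist(U,\partial U')$. Moreover
\begin{equation}\label{liminf}
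\mu\ge\varphi(q^+,q^-,\nu_q)\,\lambda\,\Ha^1\llcorner J_q .
\end{equation}
\end{theorem}

\begin{proof}
\emph{Step 1: compactness.} We may assume that $\E(X,\cdot)$ and $\D(X,\cdot)$
converge to measures $\mu$ and $\mu'$. Since $\e^2\sum\eta_p=O(\sqrt\e)$ locally,
Lemmas \ref{pert} and \ref{euler} give $c\mu'\le\mu\le C\mu'$ on bounded sets.

Use Proposition \ref{key} below with $k=1$, together with \eqref{poinc}. It shows
that $q_X$ is within $C(t+\sqrt\e)$ in $L^1_{loc}$ of its mollification at scale
$t$. So a subsequence converges to some $q$ with $|q|=1$. Passing to the limit
in \eqref{keyeq} gives \eqref{RS}, and in particular $q\in BV_{loc}$.

By the chain rule, the diffuse part of $k^{-1}(Dq^k-6ikq^kB)$ has the same total
variation for every $k$. Since the series converges, this part vanishes. Hence
$q\in\mathcal Q$.

\emph{Step 2: a flat competitor.} We use the blow-up method \cite{FM}. At
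$\Ha^1$-a.e.\ $z_0\in J_q$ the limit
$\Theta:=\lim_{R\to0}\mu(z_0+Q_R^{\nu_q})/R$ exists and is finite, and
$\mu\ge\Theta\,\Ha^1\llcorner J_q$. Fix such a jump point. After an affine
conformal change of chart, $z_0=0$, $\lambda(0)=1$ and $\nu_q=e_2$. Let
$q_0:=q^\pm(0)$ on $\{\pm x_2>0\}$, and let $Y_0$ and $\varphi_0$ be the
corresponding bicrystal and value of $\varphi$. We must show that
$\Theta\ge\varphi_0$.

Fix small $\delta,R>0$. By averaging, there is $r=r_\e\in[(1-\delta)R,R]$ with
\begin{equation}\label{trace}
\e^{-3/10}\int_{\{\dist(\cdot,\partial Q_r)<20\e^{3/10}\}}\omega(|q_X-q_0|)
\le\frac C{\delta R}\int_{Q_{2R}}\omega(|q_X-q_0|).
\end{equation}
Divide $Q_r$ dyadically into squares of side $\ell$, and take $\theta_S$ from
Lemma \ref{tree}. Define flat configurations by $X_S:=u_S(X\cap9S)$ for
$S\subset Q_r$, and $X_S:=\e Y_0$ for all other squares of the grid. Note that
\begin{equation}\label{displ}
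|u_S(z)-z|\le t:=CR\e^{3/10}\quad\text{on }9S .
\end{equation}
Apply Proposition \ref{patch} in the flat case with $\Omega=Q_{r+6\ell}$. After
division by $\e$, the resulting set is a competitor for $m((r+10\ell)/\e)$. The
outer squares contribute $O(\ell)$ to its energy. By \eqref{transfer2},
\begin{equation}\label{comp}
(1-\delta)R\varphi_0\le\e\sum_{p\in X}\Psi_p
\sum_{S\subset Q_r,\ p\in9S}\tau_S(u_S(p))+C\M+o(1).
\end{equation}
The inner sum is bounded and vanishes outside $Q_{(1+\delta)R}$. By \eqref{displ}
it equals $1+O(R)$ in $Q_{(1-2\delta)R}$. Since $\mu'\le C\mu$, the upper limit
as $\e\to0$ of the first term on the right is at most
$(1+C\delta)\Theta R+o(R)$ as $R\to0$.

\emph{Step 3: the mismatch.} Let $S,S'\subset Q_r$ be adjacent. Cover
$2S\cap2S'$ by discs $\Delta$ of radius $t$ with bounded overlap. For
$y\in\Delta$, the points $z=u_S^{-1}(y)$ and $z'=u_{S'}^{-1}(y)$ lie in
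$2\Delta$. Put $\hat q(z):=q_X(z)e^{-6iB(z_\Delta)\cdot z}$, where $z_\Delta$ is
the center of $\Delta$. The function $\theta_S(z)-B(z_\Delta)\cdot z$ is constant
on $2\Delta$ up to $O(\ell^2)$. So \eqref{transfer} gives
\[
|q_{X_S}(y)-q_{X_{S'}}(y)|\le|\hat q(z)-\hat q(z')|
+C\Big(\sup_{3S}|\theta_S-\theta_{S'}|+\eta_X(z)+\eta_X(z')+\ell^2\Big).
\]
Apply $\omega$ and integrate in $y$. Both changes of variable have bounded
Jacobian, so the first term contributes at most $C\osc(2\Delta)$, in the
notation of Proposition \ref{key}. By \eqref{osc} and Lemma \ref{tree}, the
interior pairs contribute to $\M$ at most
\[
C\frac t\ell\big(\D(X,Q_{2R})+o(1)\big)+Cr^2
+\frac C\ell\int_{Q_{2R}}\omega(\eta_X+\ell^2).
\]
The last term is $o(1)$, by Jensen's inequality, the bound
$\int\eta_X\le C\sqrt\e$ and \eqref{scales}. For the pairs across $\partial Q_r$
we use \eqref{transfer}, \eqref{trace} and $|\theta_S|\le CR$. Altogether
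\[
\limsup_{\e\to0}\M\le CR\,\mu(Q_{3R})+CR\,\omega(R)
+\frac C{\delta R}\int_{Q_{2R}}\omega(|q-q_0|).
\]
This is $o(R)$, because $0$ is a jump point. Divide \eqref{comp} by $R$, and let
$\e\to0$, $R\to0$ and $\delta\to0$, in this order.
\end{proof}

The remaining estimate examines the power $q_X^k$ at the length $k\e$.

\begin{proposition}\label{key}
Let $U\Subset U'$ be bounded and open. Let $X$ be Delone in $U'$, with
$\D:=\D(X,U')$ bounded. For each $k\le L$ we can write
\begin{equation}\label{keyeq}
\frac1k(Dq_X^k-6ikq_X^kB)=\Div\mathsf F_k+\mathsf f_k\quad\text{in }U,
\end{equation}
where $\|\mathsf F_k\|_{L^2}=O(\sqrt\e)$ uniformly in $k$, and
$\sum_{k\le L}\|\mathsf f_k\|_{L^1}\le C\D+o(1)$.

For a disc $\Delta$ with center $z_\Delta$, let
$\osc(\Delta):=\inf_{|b|=1}\int_\Delta
\omega(|q_Xe^{-6iB(z_\Delta)\cdot z}-b|)\,dz$.
If $t$ is a fixed multiple of $\e^{3/10}$, then every family of discs of radius
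$t$ in $U$ with bounded overlap satisfies
\begin{equation}\label{osc}
\sum_\Delta\osc(\Delta)\le Ct\,(\D+o(1)).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: clusters of defects.} Let $Z$ be the set of defects in $U'$, so
that $\#Z\le C\D/\e$. Put $r=r_k:=kC_0\e$. Starting from $Z_{1/2}:=Z$, let $Z_k$
be a maximal $r_k$-separated subset of $Z_{k/2}$. Every defect is within $2r$ of
$Z_k$.

Call $p\in Z_k$ \emph{isolated} if no other point of $Z_k$ is at distance less
than $1024r$. Of two points that are this close, at most one belongs to
$Z_{1024k}$. So at most $C(\#Z_k-\#Z_{1024k})$ points are not isolated. The sum
of these numbers over $k$ is at most $C\#Z$.

Let $k\le L$. For an isolated $p$ within $2\sqrt\e$ of $U$, consider the annulus
$A_p:=\{5r<|z-p|<200r\}$. On it $\dist(\cdot,Z)$ lies between $3r$ and $200r$.
These annuli therefore have bounded overlap, even as $k$ varies. Call $p$
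\emph{removable} if there is a single-valued developing map on $A_p$. If there is
none, we claim that
\begin{equation}\label{quant}
e_p:=\int_{A_p}(\eta_X^2+r^2)\ge c\e^2 .
\end{equation}
Cover $A_p$ by two sectors whose intersection has two components. Choose
developing maps $u_1,u_2$ on them that agree on the first component. By
\eqref{rig} and Poincar\'e's inequality each is close to an affine map, and the
two affine maps are close to each other. On the second component this gives
\[
\int|Du_1-Du_2|^2+r^{-2}|u_1-u_2|^2\le Ce_p .
\]
There $u_2=e^{ij\pi/3}u_1+b$, and either the rotation or $b\in\e\Lambda$ is
nontrivial. This proves \eqref{quant}.

Let $N_k$ be the number of nonremovable points of $Z_k$ within $2\sqrt\e$ of $U$.
Since $r^4=o(\e^2)$ and $\int\eta_X^2\le C\e\D$ near $U$, we conclude that
\begin{equation}\label{count}
\e\sum_{k\le L}N_k\le C\D .
\end{equation}

\emph{Step 2: rotation and strain.} Fix $k$. Around each removable $p$, use a
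cut-off in $\{5r<|z-p|<10r\}$ to join $u$ to the affine map given by \eqref{rig}
and Poincar\'e's inequality on $A_p$. The new map $u$ is uniformly Lipschitz on
the disc $\{|z-p|<200r\}$. On that disc
$\int|Du-\lambda(p)\bar a|^2\le Ce_p$.

In these discs, and wherever developing maps exist, write
\[
\partial_zu=\lambda e^{-i\theta}(1+\alpha),\qquad
\partial_{\bar z}u=\lambda e^{-i\theta}\beta,\qquad \tilde q:=e^{6i\theta},
\]
with $\theta$ real and $\alpha\ge-1$. The functions $\alpha,\beta,\tilde q$ do not
depend on the choice of developing map. Elsewhere put $\alpha=\beta=0$ and
$\tilde q=q_X$. Outside the modified discs,
$|\alpha|+|\beta|+|\tilde q-q_X|\le C(\eta_X+\e)$.

The function $s(z):=\min\{\sqrt\e,\max\{r,\dist(z,Z)/100\}\}$ has Lipschitz
constant $1/100$. Take a Whitney cover of $U$ by squares $W$ of side
$s=s(z_W)$, with bounded overlap, and a partition of unity with
$|\nabla\chi_W|\le C/s$. Call $W$ \emph{good} if $\dist(z_W,Z)>100r$, or if $z_W$
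is within $102r$ of a removable point $p$. Put $W^*:=W$ in the first case and
$W^*:=A_p$ otherwise. There are at most $CN_k$ other squares. We call them
\emph{bad}. They have side $r$ and miss the modified discs.

On a good square there are constants $\lambda_W,\theta_W$ such that the bounded
function $h:=|Du-\lambda_We^{-i\theta_W}|+s$ satisfies
\[
\int_Wh^2\le C\int_{W^*}(\eta_X^2+s^2).
\]
Let $\vartheta:=\theta-\theta_W\in(-\pi,\pi]$ and $\psi:=\log(\lambda/\lambda_W)$.
Then $\vartheta,\psi,\alpha,\beta$ are all $O(h)$. The identity
$\partial_{\bar z}\partial_zu=\partial_z\partial_{\bar z}u$ becomes
\[
\partial_{\bar z}\big(\psi-i\vartheta+\alpha+O(h^2)\big)
=\partial_z\big(\beta+O(h^2)\big).
\]
Its real and imaginary parts say that
\[
D\vartheta=B+\Div\big(\mathsf e+O(h^2)\big),
\]
where the matrix $\mathsf e$ is a fixed real-linear function of $(\alpha,\beta)$.
In particular $\mathsf e$ does not depend on $W$.

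\emph{Step 3: summation.} Consider the distribution
\[
\mathsf T:=\Div\Big(\frac{\tilde q^k}{6ik}\,\mathrm{Id}-\tilde q^k\mathsf e\Big)
-\tilde q^kB .
\]
On a good square, expand $\tilde q^k=e^{6ik\theta_W}e^{6ik\vartheta}$ in
$\vartheta$. By Step 2 the linear terms cancel, and
\[
\mathsf T=\Div\mathsf R_W+\mathsf r_W,\qquad
|\mathsf R_W|\le C\min\{kh^2,h\},\qquad|\mathsf r_W|\le Ckh .
\]
On a bad square, the definition of $\mathsf T$ is such a decomposition, with
$|\mathsf R_W|\le C(k^{-1}+\eta_X)$ and $|\mathsf r_W|\le C$. Hence
\[
\mathsf T=\Div\sum_W\chi_W\mathsf R_W
+\sum_W(\chi_W\mathsf r_W-\mathsf R_W\nabla\chi_W).
\]
The bad squares and the modified discs have total area $O(k^2\e)$. So
$\sum\chi_W\mathsf R_W$, $\mathsf e$ and $(\tilde q^k-q_X^k)/k$ are all
$O(\sqrt\e)$ in $L^2$. Up to bounded factors, they make up $\mathsf F_k$. The
term $(\tilde q^k-q_X^k)B$ is $O(k\sqrt\e)$ in $L^1$, and goes into $\mathsf f_k$.
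It remains to estimate the last sum in $L^1$.

A good square contributes at most
\[
C\frac ks\int_{W^*}\eta_X^2+Cks|W|.
\]
On $W^*$ the distance $d_Z$ to $Z$ is at least $k\e$, and $s$ is comparable to
$\min\{\sqrt\e,d_Z\}$. The total over all good squares and all $k\le L$ is thus
at most
\[
C\int\eta_X^2\sum_{k\le d_Z/\e}\frac k{d_Z}+O(L\sqrt\e)\le C\D+o(1).
\]
A bad square contributes at most
\[
C\Big(r^2+\frac rk+\frac1r\int_W\eta_X\Big)
\le C\e+\frac C{k\e}\int_{W\cap\{\eta_X>1/k\}}\eta_X .
\]
Since $\sum_{k>1/\eta}\eta/k\le2\eta^2$, the total is at most $C\D$ by
\eqref{count}. This proves \eqref{keyeq}.

\emph{Step 4: oscillation.} On a disc $\Delta$ let
$\hat q:=q_Xe^{-6iB(z_\Delta)\cdot z}$. By \eqref{keyeq}, the derivative of
$\hat q^k/k$ is the divergence of a field of modulus $|\mathsf F_k|$, plus a
function bounded by $|\mathsf f_k|+Ck|\mathsf F_k|+Ct$. Take $b=\hat q(z')$ and
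average over $z'\in\Delta$. By \eqref{omega} and \eqref{poinc},
\[
\osc(\Delta)\le\frac{Ct^2}L+Ct\sum_{k\le L}\Big(\|\mathsf f_k\|_{L^1(\Delta)}
+k\|\mathsf F_k\|_{L^1(\Delta)}+\|\mathsf F_k\|_{L^2(\Delta)}+t^3\Big).
\]
There are $O(t^{-2})$ discs. Summing and dividing by $t$, we obtain $C\D+o(1)$
plus terms of order $(Lt)^{-1}+L\sqrt\e+(\sqrt\e/t+t)\log L$. These tend to zero.
\end{proof}

\begin{remark}\label{RSlaw}
It follows that $\varphi(b^+,b^-,\nu)\ge c\,\omega(|b^+-b^-|)$. Indeed, take
almost optimal competitors in \eqref{phi} and scale them by $\e=1/T$. By
\eqref{coerc}, their distortion $\D$ in $Q^\nu_{1+2\delta}$ is at most
$C(\varphi+\delta)+o(1)$. Their limit $q$ equals $b^\pm$ outside $Q_1^\nu$. So
$|Dq^k|(Q^\nu_{1+\delta})\ge|(b^+)^k-(b^-)^k|$ by slicing. Now use \eqref{RS} and
\eqref{omega}, and let $\delta\to0$.
\end{remark}

\section{Upper bound}

\begin{theorem}\label{upper}
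Let $q\in\mathcal Q$ with $\I(q)<\infty$, and let $R\ge1$ and $\delta>0$. There
are squares $\Omega_\e\to Q_R$ and a family $X$, tame in $\Omega_\e$, such that
\[
\limsup_{\e\to0}\E(X,\Omega_\e)\le\I(q)+\delta .
\]
\end{theorem}

\begin{proof}
It suffices to obtain the bound $\I(q)+C\delta$, with $C$ depending on $R$. By
Remark \ref{RSlaw}, $\omega(|q^+-q^-|)$ is integrable on $J_q\cap Q_{2R}$. As $J_q$
is rectifiable, there is a finite union $\Gamma$ of disjoint compact $C^1$ arcs
with
\[
\int_{J_q\cap Q_{2R}\setminus\Gamma}\omega(|q^+-q^-|)\,d\Ha^1<\delta .
\]
Let $\delta':=\delta/(1+\Ha^1(\Gamma))$. The traces $q^\pm$ on $\Gamma$ coincide
a.e.\ outside $J_q$, and there $\varphi=0$. Approximate the traces by step
functions, cut $\Gamma$ accordingly, and discard short pieces. Since $\varphi$ is
continuous, we may assume that each of the disjoint arcs $\Gamma_i$ carries
constants $b_i^\pm,\nu_i$, with normal within $\delta'$ of $\nu_i$, and that
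\[
\sum_{i,\pm}\int_{\Gamma_i}\omega(|q^\pm-b_i^\pm|)\,d\Ha^1\le\delta,\qquad
\sum_i\varphi_i\int_{\Gamma_i}\lambda\,d\Ha^1\le\I(q)+\delta .
\]
Here $\varphi_i:=\varphi(b_i^+,b_i^-,\nu_i)$. Let $Y_i$ be the profile of
Proposition \ref{profile} with error $\delta'$. Let $b_i(z):=b_i^\pm$ on the two
sides of $\Gamma_i$.

Take a grid of side $\ell$, whose position will be chosen below. If
$\dist(z_S,\Gamma_i)\le2\ell$, call $S$ an \emph{interface square}. In that case
let $y_S\in\Gamma_i$ be nearest to $z_S$, and put
\[
\theta_S(z_S)=0,\qquad X_S:=u_S^{-1}\big(\e Y_i+u_S(y_S)\big).
\]
For the other squares, called \emph{plain}, put
\[
e^{6i\theta_S(z_S)}=q(z_S),\qquad X_S:=u_S^{-1}(\e\Lambda).
\]
There are at most $C\Ha^1(\Gamma)/\ell$ interface squares. Outside a strip of
width $O(\e)$ in each of them, all distortions are $O(\ell^2)$. So $\D_0$ is
bounded. The boundedly many squares near the ends of the arcs contribute $o(1)$
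to the estimates below, and we ignore them.

\emph{The mismatch.} Two adjacent plain squares contribute to $\M$ at most
\[
C\ell\,\omega\Big(\Big|q(z_{S'})-q(z_S)\exp\Big(6i\int_{[z_S,z_{S'}]}B\cdot dz\Big)\Big|\Big)
+C\ell\,\omega(\ell^2).
\]
The segment $[z_S,z_{S'}]$ misses $\Gamma$. Since $\nabla q=6iqB$, for a.e.\
position of the grid the first term is at most $C\ell$ times the sum of
$\omega(|q^+-q^-|)$ over the jumps on this segment. By slicing, the mean of these
contributions over all positions of the grid adds up to at most $C\delta+o(1)$.

In the remaining pairs we compare both orientations with $b_i$. For an interface
square, $|q_{X_S}-b_i|\le C\ell$ on $2S$ outside a set of area $C\delta'\ell^2$.
These squares contribute at most $C\delta+o(1)$ in total. A plain square next to
an interface square contributes at most
$C\ell\,\omega(|q(z_S)-b_i(z_S)|+\ell)$. The mean of the sum of these terms is at
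most
\[
\frac C\ell\sum_i\int_{\{\dist(\cdot,\Gamma_i)\le3\ell\}}\omega(|q-b_i|)+o(1)
\le C\delta+o(1),
\]
by the trace theorem. So the grid can be placed with $\M\le C\delta+o(1)$.

\emph{The energy.} Apply Proposition \ref{patch} to a square within $O(\ell)$ of
$Q_R$. By \eqref{transfer2} we may replace each $\Psi_p$ by its flat value. This
is zero for plain squares. For an interface square, $\tau_S\circ u_S^{-1}$ varies
by $O(\e/\ell)$ on the part of each block of $\e Y_i$ where $\Psi_p\ne0$. Let
$l_S$ be the line through $y_S$ with normal $\nu_i$. Proposition \ref{profile}
bounds the contribution of $S$ by
\[
(\varphi_i+\delta')\int_{l_S}\tau_S\lambda\,d\Ha^1+o(\ell)
\le\varphi_i\int_{\Gamma_i}\tau_S\lambda\,d\Ha^1+C\delta'\ell+o(\ell).
\]
Since $\sum_S\tau_S=1$, the total is at most $\I(q)+C\delta+o(1)$. Tameness
follows as in Proposition \ref{crystal}, because $\eta_p\le C\ell^2$ for all but
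$o(\e^{-2})$ points.
\end{proof}

We still have to fill the cap around $\infty$ and to adjust the number of points.
One construction does both.

\begin{lemma}\label{close}
Let $\e=(A/n)^{1/2}$, and let $X$ be tame in squares $\Omega_\e\to Q_R$, with
$R\ge1$. Then, with $C$ independent of $R$ and $X$,
\[
\limsup_{n\to\infty}\frac{E_n-GA^2/n}{\e^3}
\le\limsup_{n\to\infty}\E(X,\Omega_\e)+\frac CR .
\]
\end{lemma}

\begin{proof}
In the chart $1/z$, the cap $M\setminus\Omega_\e$ lies in $Q_{5/R}$, and its
boundary has length at most $C/R$. Let $X^\pm$ be given by Proposition
\ref{crystal} in this square, at the scales $\e(1\pm\sqrt\e)$. Measured at scale
$\e$, their distortions increase by at most $C\sqrt\e$. So they still satisfy
$\D\le CR^{-2}+o(1)$.

Cut the cap by a vertical line. Use $X^-$ on its left, $X^+$ on its right, and
$X$ in $\Omega_\e$. Restore separation by thinning out the points near the cuts.
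This gives a set $X'\subset M$ that is Delone with an absolute constant. At most
$C/(R\e)$ points are affected by the cuts. Hence $\D(X',M)$ is bounded, and
\[
\E(X',M)\le\E(X,\Omega_\e)+C/R+o(1).
\]
Suppose that the cap is filled by $X^\pm$ alone, with $N_\pm\ge c(R\e)^{-2}$
points. Add up the areas in Proposition \ref{reduce}, each at its own scale. By
tameness,
\[
n=\#X'+\big((1\pm\sqrt\e)^2-1\big)N_\pm+o(\e^{-3/2}).
\]
So $\#X'<n$ in one case and $\#X'>n$ in the other. Moving the line by $\e$
changes $\#X'$ by at most $C/(R\e)$. For some position of the line, therefore,
$0\le n-\#X'\le C/(R\e)$. Now apply \eqref{red}.
\end{proof}

\begin{theorem}\label{main}
Let $K\subset\R^3$ be a convex body with $C^\infty$ boundary and positive Gauss
curvature, and let $f$ satisfy {\rm(i)--(ii)}. Then $\I$ attains its minimum
$\gamma$ on $\mathcal Q$, we have $0<\gamma<\infty$, and
\[
E_n=\frac5{18\sqrt3}\,\frac{A^2}n+\gamma\Big(\frac An\Big)^{3/2}+o(n^{-3/2}).
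\]
Every sequence of minimizers $X_n$ has a subsequence along which $q_{X_n}$
converges in $L^1_{loc}$ to a minimizer $q$ of $\I$, and $\E(X_n,\cdot)$ converges
weakly$^*$ on $M$ to $\varphi(q^+,q^-,\nu_q)\lambda\,\Ha^1\llcorner J_q$.
\end{theorem}

\begin{proof}
Let $\e=(A/n)^{1/2}$, $\gamma_n:=\e^{-3}(E_n-GA^2/n)$ and
$\gamma:=\inf_{\mathcal Q}\I$.

\smallskip
1. \emph{Liminf inequality.} Proposition \ref{crystal} and Lemma \ref{close},
with $R=1$, give $\gamma_n\le C$. Apply Proposition \ref{reduce} to $X_n$, and
Lemma \ref{euler} to a partition of unity for the two charts. Since
$\e^2\sum\eta_p\le C(\e\D(X_n,M))^{1/2}$, we get
\[
\gamma_n\ge c\,\D(X_n,M)-C(\e\D(X_n,M))^{1/2}-C\e .
\]
So $\D(X_n,M)$ is bounded, and $\gamma_n=\E(X_n,M)+o(1)$. Along a subsequence of
any given subsequence, $\E(X_n,\cdot)$ converges to a measure $\mu$ on $M$. This
measure is nonnegative by Lemma \ref{euler}. Theorem \ref{lower} gives
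$q\in\mathcal Q$ with
\begin{equation}\label{chain}
\lim\gamma_n=\mu(M)\ge\mu(\C)\ge\I(q)\ge\gamma .
\end{equation}
In particular $\gamma<\infty$.

\smallskip
2. \emph{Limsup inequality.} Theorem \ref{upper} and Lemma \ref{close} give
$\limsup\gamma_n\le\I(q')+\delta+C/R$ for all $q'\in\mathcal Q$, $\delta>0$ and
$R\ge1$. Hence $\gamma_n\to\gamma$, and equality holds throughout \eqref{chain}.
So $q$ is a minimizer, and \eqref{liminf} is an equality of measures on $M$.

\smallskip
3. \emph{Positivity.} If $\I(q)=0$, then $q$ has no jumps, by Remark
\ref{RSlaw}. Then $Dq=6iqB$, so $q$ is smooth and
$\operatorname{curl}B=-\Delta\log\lambda=0$. Thus $g$ is flat, which contradicts
the Gauss--Bonnet theorem.
\end{proof}

\begin{remark}
A facet that is not a hexagon has $\eta_p\ge c$. Hence every weak$^*$ limit of
the counting measures of such facets, divided by $\sqrt n$, is carried by the
rectifiable set $J_q$ of a minimizer $q$. The argument for positivity is local,
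so $J_q$ meets every open set on which $g$ is not flat.
\end{remark}

\begin{remark}
Let $\gamma_0$ be the value of $\gamma$ for the round metric of the unit sphere.
By Lindel\"of's theorem \cite{G07}, among convex polytopes with given outer
normals the quotient $S^3/V^2$ of surface area $S$ and volume $V$ is least for the
one circumscribed about a ball. For the unit ball, $S^3/V^2=27V$. Theorem
\ref{main} therefore shows that the least isoperimetric quotient of a convex
polyhedron with $n$ faces is
\[
36\pi+\frac{20\sqrt3\,\pi^2}{n}+\frac{108\,\pi^{3/2}\gamma_0}{n^{3/2}}+o(n^{-3/2}).
\]
Next take $f=\arccos^2\frac1{1+t}$ on the unit sphere. The integrand is then the
square of the geodesic distance to $X$, truncated at $\pi/2$. The truncation
does not affect minimizers for large $n$. So
\[
\min_{\#X=n}\int_{\Sp^2}\dist^2(x,X)\,d\Ha^2
=\frac{40\pi^2}{9\sqrt3\,n}+\frac{8\pi^{3/2}\gamma_0}{n^{3/2}}+o(n^{-3/2}),
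\]
with the same constant $\gamma_0$.
\end{remark}

\end{document}
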